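# Annealing through First-order Transitions: Polynomial-time Sampling and Counting for Monotone Systems with a Continuous Direction

Claude

*Autonomous unpublished manuscript*

## Abstract

Simulated annealing reduces counting to sampling, provided one can sample at every temperature of the cooling schedule. For monotone systems, such as the ferromagnetic Ising model with fields of both signs, first-order phase transitions defeat the usual samplers. We prove that this obstacle disappears when the system is translation invariant in one continuous direction. If one end is fixed to the lowest state and the other to the highest, the Glauber dynamics on a fine discretization mixes in polynomial time at every temperature. No correlation decay or zero-freeness is assumed.

Imaginary time is such a direction. We obtain a classical randomized polynomial-time algorithm for the ground state energy of every Hamiltonian made of arbitrary single-qubit terms and a submodular diagonal term. This includes the ferromagnetic transverse-field Ising model with arbitrary fields on any graph. The class is maximal, since allowing any non-submodular diagonal interaction makes the problem StoqMA-complete. We also obtain polynomial-time algorithms for the ground state energy of the ferromagnetic quantum Potts model, and for the pressure of the continuum Widom–Rowlinson gas at all activities.

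## 1 Introduction

A partition function can be estimated by sampling along a path of temperatures. Štefankovič, Vempala and Vigoda [26] gave a nearly optimal reduction of this kind, and matching upper and lower bounds are now known over a wide range of parameters [14, 18]. The reach of the method is therefore limited by the sampler, which has to work along the whole path. This paper gives a general class of systems, including systems with first-order transitions, for which the simplest sampler does so.

**Definition 1.1.** A *monotone system* is a nonzero function $w:\{0,1\}^N\to[0,\infty)$ such that
$$w(x\wedge y)\,w(x\vee y)\ge w(x)\,w(y)\qquad\text{for all }x,y. \tag{1}$$
Its partition function is $Z=\sum_x w(x)$ and its Gibbs distribution is $\mu=w/Z$.

Examples are the ferromagnetic Ising model with arbitrary fields, the random-cluster form of the ferromagnetic Potts model, and independent sets in bipartite graphs. Each is at least as hard to approximate as #BIS [9, 11, 12], and none is known to have a fully polynomial randomized approximation scheme (FPRAS). Liu and Yin [20] recently gave an algorithm for positive monotone systems that runs in time $\exp(\widetilde O(N^{1/3}))$.

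We study monotone systems made of many identical thin layers. The main example comes from quantum mechanics. Let $X_i$ be the matrix on $\mathbb R^{\{0,1\}^n}$ that flips bit $i$. Let $V:\{0,1\}^n\to\mathbb R$ be *submodular*, meaning that $e^{-V}$ satisfies (1), and regard $V$ as a diagonal matrix. Set
$$H=V-\sum_{i=1}^n\Gamma_iX_i,\qquad \Gamma_i\ge0. \tag{2}$$
When $V$ is a cut function plus a linear function, $H$ is the ferromagnetic transverse-field Ising model with arbitrary longitudinal fields. When all $\Gamma_i=0$, finding the least eigenvalue $E_0$ of $H$ is submodular minimization. Path integral Monte Carlo writes $\operatorname{tr}e^{-\beta H}$ as the partition function of a monotone system whose layers are slices of imaginary time, arranged in a circle.

Efficient algorithms were known under additional hypotheses. Bravyi [2] treated the model without longitudinal fields, using the Ising algorithm of Jerrum and Sinclair [16], which needs fields of one sign. Bravyi and Gosset [4] treated XY ferromagnets through perfect matchings. Path integral Monte Carlo mixes rapidly in one dimension for $\beta=O(\log n)$ [6] and at high temperature [7], but it can fail in general [15]. With couplings of both signs, estimating $E_0$ is StoqMA-complete [5].

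Our main result is that a change of boundary condition makes the method work for every Hamiltonian (2). Cut the circle, fix the first slice to $0^n$, and fix the last to $1^n$. The Glauber dynamics then has relaxation time polynomial in $n$, $\beta$ and the interaction strengths. Annealing gives an FPRAS for the matrix entry $\langle1^n|e^{-\beta H}|0^n\rangle$. From this entry we compute $E_0$ to additive error $\varepsilon$ in polynomial time, even when the spectral gap of $H$ is exponentially small.

The proof has two steps. First, a monotone chain that mixes slowly has a bottleneck that is an increasing set. Second, translating the configuration by one layer moves a noticeable amount of probability into every nontrivial increasing set. To see the latter, we add a field that grows very slowly along the layers, so that a translation acts like a uniform increase of the field. A translation by one thin layer can be carried out by single flips at almost no cost, so there is no bottleneck.

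Several earlier ideas are related. Comparing a solution with its translate is the sliding method of Berestycki and Nirenberg [1]. A shift also proves threshold saturation for spatially coupled codes [19, 28], whose deterministic recursions escape metastable fixed points when seeded at a boundary. If each bit changes only once, our distribution is log-concave in the times of the changes, by convexity of the Lovász extension [21]. In general the bits change many times and that convexity is not available.

We do not obtain an FPRAS for #BIS or for $\operatorname{tr}e^{-\beta H}$. Section 8 explains where the method stops.

Section 2 collects facts about monotone chains, and Section 3 shows that the usual boundary condition mixes slowly. The mixing results are Theorems 4.2 and 4.4. The algorithms are Theorems 5.1 and 5.2. Two routine proofs are postponed to Section 6, and Section 7 contains further applications.

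## 2 Monotone Glauber dynamics

Let $w$ be a monotone system with support $\Omega$. Write $|x|$ for the number of ones in $x$. A set $A\subseteq\Omega$ is *increasing* if its indicator is an increasing function on $\Omega$. The FKG inequality [10] says that any two increasing functions have nonnegative covariance under $\mu$. Multiplying $w$ by the exponential of a linear function preserves (1). We write $\mu_t(x)\propto\mu(x)e^{t|x|}$.

The *Glauber dynamics* $P$ picks a uniform coordinate and resamples it from its conditional distribution. It is an average of orthogonal projections in $L^2(\mu)$, so its eigenvalues lie in $[0,1]$. By (1), the conditional probability of a one increases with the other coordinates. Hence $P$ maps increasing functions to increasing functions.

Let $Q(x,x')=\mu(x)P(x,x')$. If $x,x'\in\Omega$ differ in one coordinate, then
$$Q(x,x')=\frac1N\,\frac{\mu(x)\mu(x')}{\mu(x)+\mu(x')}\ge\frac{\min\{\mu(x),\mu(x')\}}{2N}. \tag{3}$$
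The relaxation time is $\tau_2=1/(1-\lambda_2)$, where $\lambda_2$ is the second eigenvalue of $P$. Started from $x_0$, the chain is within variation distance $\delta$ of $\mu$ after $\lceil\tau_2\ln(1/(\delta\mu(x_0)))\rceil$ steps.

The next lemma combines Cheeger's inequality [25] with the existence of an increasing second eigenfunction (see [22]). We prove it in Section 6.

**Lemma 2.1.** *If $Q(A,A^c)\ge\phi\,\mu(A)\mu(A^c)$ for every increasing set $A$, then $\tau_2\le8/\phi^2$.*

We also need a standard steepness inequality (see [13, Chapter 2]).

**Lemma 2.2.** *For every increasing $A$ and $s\ge0$,*
$$\mu(A)-\mu_{-s}(A)\ge(1-e^{-s})\,\mu(A)\mu(A^c).$$

**Proof:**
The function $|x|-\mathbf 1_A(x)$ is increasing. By FKG,
$$\frac{d}{dt}\mu_t(A)=\operatorname{Cov}_{\mu_t}(\mathbf 1_A,|x|)\ge\mu_t(A)\mu_t(A^c).$$
So the odds of $A$ drop by a factor of at least $e^s$ between $t=0$ and $t=-s$. With $p=\mu(A)$ this gives $\mu_{-s}(A)\le pe^{-s}/(1-p+pe^{-s})$, which implies the claim. ∎

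Finally, we use the product estimator of Dyer and Frieze [8], as stated in [26].

**Theorem 2.3.** *Let $Y_1,\dots,Y_\ell$ be independent nonnegative random variables with $\mathrm E(Y_j^2)\le B\,\mathrm E(Y_j)^2$. Average $16B\ell/\varepsilon^2$ samples of each. With probability at least $3/4$, the product of the averages is within a factor $1\pm\varepsilon$ of $\prod_j\mathrm E(Y_j)$.*

By coupling, samples with inverse polynomial variation error suffice. Taking medians raises the success probability as desired.

## 3 Lower bound for periodic boundary conditions

From now on $V$ is given by an evaluation oracle. After adding a constant we assume $0\le V\le W$ for a known $W$. Put
$$M=W+\sum_i\Gamma_i,$$
so that $\|H\|\le M$. For a time step $h>0$, define
$$\theta_i=\tanh(h\Gamma_i),\qquad K(x,y)=\prod_{i=1}^n\theta_i^{|x_i-y_i|}.$$
The matrix $K$ is a scalar multiple of $\exp(h\sum_i\Gamma_iX_i)$.

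The usual path integral has layers $x^1,\dots,x^L\in\{0,1\}^n$, step $h=\beta/L$, and weight
$$\prod_{k=1}^LK(x^k,x^{k+1})\,e^{-hV(x^k)},\qquad x^{L+1}=x^1.$$
The following familiar example shows that thin layers alone do not help.

**Lemma 3.1.** *Let $n$ be even, $\beta=1$, $\Gamma_i=1/n$ and $V(x)=|x|(n-|x|)$. For every $L\ge2$, the Glauber dynamics of the periodic system has $\tau_2\ge e^{\Omega(n\ln n)}$.*

**Proof:**
The two constant configurations give $Z\ge2$. For one site, the nonconstant histories have total $K$-weight at most $2(\cosh(1/n)-1)\le2/n^2$, and all histories have total weight at most $3$.

Let $B=\{|x^1|=n/2\}$. If $x\in B$ has at most $n/4$ nonconstant sites, then $V(x^k)\ge3n^2/16$ for all $k$. Hence
$$w(B)\le3^ne^{-3n^2/16}+6^n(2/n^2)^{n/4}=e^{-\Omega(n\ln n)}.$$
By symmetry $\{|x^1|>n/2\}$ has probability $1/2-o(1)$, and the chain can leave this set only by entering $B$. ∎

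## 4 Sliding systems

Consider a monotone system whose $N=nL$ coordinates are grouped into layers $x^1,\dots,x^L\in\{0,1\}^n$.

**Definition 4.1.** The system *slides with congestion $\rho$* if there are a decreasing set $D\subseteq\{0,1\}^n$ and an increasing set $U\subseteq\{0,1\}^n$ with the following properties.

- **(S1)** The events $x^1\in D$ and $x^L\in U$ have positive probability. Moreover, there are independent random variables $a\in D$, $y\in(\{0,1\}^n)^{L-1}$ and $b\in U$ such that
$$(a,y)\sim\mu(\,\cdot\mid x^1\in D),\qquad (y,b)\sim\mu(\,\cdot\mid x^L\in U).$$
- **(S2)** One can assign to each $(a,y,b)$ a path of single flips from $(a,y)$ to $(y,b)$ so that every state $x$ is visited at most $\rho\,\mu(x)$ times in expectation.

Property (S1) expresses translation invariance with a low boundary on the left and a high boundary on the right. Property (S2) asks only for paths between a configuration and its own translate. The canonical path method, by contrast, needs paths between independent configurations.

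**Theorem 4.2.** *If a monotone system slides with congestion $\rho$, then its Glauber dynamics satisfies*
$$\tau_2\le10^5\rho^2n^4L^6.$$

The theorem rests on the following lemma, which uses only (S1).

**Lemma 4.3.** *For every increasing set $A$,*
$$\Pr\big((a,y)\notin A,\ (y,b)\in A\big)\ge\frac{\mu(A)\mu(A^c)}{2e^3nL^2}.$$

**Proof:**
Let
$$s=\frac1{nL^2},\qquad R(x)=\sum_{k=1}^Lk\,|x^k|,\qquad \tilde\mu(x)\propto\mu(x)e^{sR(x)}.$$
Then $0\le sR\le1$, and $\tilde\mu$ is again the Gibbs distribution of a monotone system. The function $R$ satisfies
$$R(y,b)-L|b|=\sum_{k=1}^{L-1}k\,|y^k|=R(a,y)-|(a,y)|. \tag{4}$$

Reweight the law of $(a,y,b)$ by $e^{sR(y,b)}$, and call the result $\widetilde\Pr$. By (4), the weight is a function of $y$ times a function of $b$, so the three variables remain independent. By (S1) and (4), under $\widetilde\Pr$ we have
$$(y,b)\sim\tilde\mu(\,\cdot\mid x^L\in U),\qquad (a,y)\sim\tilde\mu_{-s}(\,\cdot\mid x^1\in D).$$
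The first event we condition on is increasing and the second is decreasing. By FKG and Lemma 2.2,
$$\widetilde\Pr\big((y,b)\in A\big)-\widetilde\Pr\big((a,y)\in A\big)\ge\tilde\mu(A)-\tilde\mu_{-s}(A)\ge\frac s2\,\tilde\mu(A)\tilde\mu(A^c).$$
The left side is at most $\widetilde\Pr((a,y)\notin A,\ (y,b)\in A)$. Since $0\le sR\le1$, we have $\Pr\ge\widetilde\Pr/e$ and $\tilde\mu\ge\mu/e$. The lemma follows. ∎

**Proof of Theorem 4.2:**
Let $A$ be increasing. On the event in Lemma 4.3, the path from (S2) takes a step from some $x\notin A$ to a neighbor $x'\in A$. The expected number of such steps from $x$ to $x'$ is at most $\rho\min\{\mu(x),\mu(x')\}$. By (3) this is at most $2nL\rho\,Q(x,x')$. Summing over the boundary of $A$,
$$Q(A,A^c)\ge\frac{\mu(A)\mu(A^c)}{4e^3\rho\,n^2L^3}.$$
Lemma 2.1 gives $\tau_2\le128e^6\rho^2n^4L^6$, and $128e^6<10^5$. ∎

### 4.1 Path integrals slide

Assume all $\Gamma_i>0$, and let $h=\beta/(L+1)$. Define
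$$w(x)=\prod_{k=0}^LK(x^k,x^{k+1})\prod_{k=1}^Le^{-hV(x^k)},\qquad x^0=0^n,\quad x^{L+1}=1^n. \tag{5}$$
Each factor satisfies (1), because $V$ is submodular and $\theta_i<1$.

**Theorem 4.4.** *If $L\ge2n+6\beta M$, then the system (5) slides with congestion $3L$. Consequently $\tau_2\le10^6n^4L^8$.*

**Proof:**
Let $w'$ and $Z'$ be the weight and partition function of the same system with $L-1$ layers and the same $h$. Take $D=\{0^n\}$ and $U=\{1^n\}$. Both $w(0^n,y)$ and $w(y,1^n)$ are constant multiples of $w'(y)$. So (S1) holds with $y\sim w'/Z'$.

For the path, put $y^0=0^n$ and $y^L=1^n$. In phase $k=1,\dots,L$, change layer $k$ from $y^{k-1}$ to $y^k$ one bit at a time. During this phase the state has the form
$$x=(y^1,\dots,y^{k-1},z,y^k,\dots,y^{L-1}),\qquad z_i\in\{y_i^{k-1},y_i^k\}.$$
For such $z$ we have $K(y^{k-1},z)K(z,y^k)=K(y^{k-1},y^k)$. Hence
$$w(x)=e^{-hV(z)}w'(y)\ge e^{-1/6}w'(y).$$
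The state $x$ and the phase $k$ determine $y$, and no state occurs twice in one phase. So the expected number of visits to $x$ is at most $Le^{1/6}(Z/Z')\mu(x)$. It remains to prove $Z\le2Z'$.

Let $J(x)$ be the number of pairs $(i,k)$, $0\le k\le L$, with $x_i^k\ne x_i^{k+1}$. Every site changes an odd number of times, so the total $K$-weight of the histories of site $i$ is $g(\theta_i)$, where
$$g(\theta)=\sum_{j\text{ odd}}\binom{L+1}j\theta^j,\qquad (L+1)\theta\le g(\theta)\le(L+1)\theta\,e^{L\theta}. \tag{6}$$
Since $L\theta_i\le\beta\Gamma_i$,
$$\mathrm E_\mu\big(2^J\big)\le e^{\beta W}\prod_i\frac{g(2\theta_i)}{g(\theta_i)}\le2^ne^{2\beta M}.$$
By Jensen's inequality, $\mathrm E_\mu(J)\le n+3\beta M\le L/2$. Therefore
$$\sum_{k=1}^L\mu(x^k=x^{k-1})\ge L/2.$$
If $x^k=x^{k-1}$, then deleting layer $k$ does not decrease the weight, and for fixed $k$ the deletion is injective. So each term of the sum is at most $Z'/Z$, which gives $Z\le2Z'$. ∎

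## 5 The annealing algorithm

Running times count arithmetic operations and evaluations of $V$. Write
$$a(\beta)=\langle1^n|e^{-\beta H}|0^n\rangle.$$

**Theorem 5.1.** *Let $H$ be as in (2). There is a randomized algorithm that, with probability at least $3/4$, computes $a(\beta)$ within a factor $1\pm\varepsilon$. Its running time is polynomial in $n$, $\beta M$ and $1/\varepsilon$.*

**Theorem 5.2.** *Let $H=V+\sum_iH_i$, where $V$ is diagonal and submodular and $H_i$ is an arbitrary Hermitian operator on qubit $i$. Suppose $\|V\|$ and all $\|H_i\|$ are at most $B$.*

*(a) With probability at least $3/4$, one can compute $E_0$ to additive error $\varepsilon$ in time polynomial in $n$ and $B/\varepsilon$.*

*(b) Suppose the two lowest eigenvalues of $H$ differ by at least a given $\Delta>0$, and let $\psi$ be the ground state. One can sample from $|\psi(x)|^2$ within variation distance $\varepsilon$ in time polynomial in $n$, $B/\Delta$ and $1/\varepsilon$.*

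Since $a(\beta)$ may be exponentially small, we need a relative bound on the discretization error. It is proved in Section 6.

**Lemma 5.3.** *Let all $\Gamma_i>0$, let $0<\varepsilon\le1/4$, and suppose*
$$L\ge\frac{\beta W}{\varepsilon}\big(n+2\beta M+\log_2(1/\varepsilon)+1\big).$$
*Let $Z$ be the partition function of (5), and let $C=\prod_i\cosh^{L+1}(h\Gamma_i)$. Then $|CZ-a(\beta)|\le3\varepsilon\,a(\beta)$. If $L$ is odd, the middle layer under $\mu$ is within variation distance $3\varepsilon$ of the distribution proportional to*
$$\langle1^n|e^{-\beta H/2}|x\rangle\,\langle x|e^{-\beta H/2}|0^n\rangle. \tag{7}$$

**Proof of Theorem 5.1:**
If some $\Gamma_i=0$, then $a(\beta)=0$. Otherwise choose a polynomial $L$ that satisfies Theorem 4.4, and Lemma 5.3 with $\varepsilon/10$. It suffices to estimate $Z$ within a factor $1\pm\varepsilon/3$.

For $t\in[0,1]$, let $Z(t)$ and $\mu^{(t)}$ be defined by (5) with $tV$ in place of $V$. The value $Z(0)=\prod_ig(\theta_i)$ is explicit. Use the cooling schedule $t_j=j/\ell$ with $\ell=\lceil\beta W\rceil+1$. For $x\sim\mu^{(t_j)}$, the variable
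$$Y_j=\exp\Big(-\frac h\ell\sum_{k=1}^LV(x^k)\Big)$$
lies in $[1/e,1]$ and has mean $Z(t_{j+1})/Z(t_j)$. By Theorem 2.3, $O(\ell^2/\varepsilon^2)$ samples suffice.

Theorem 4.4 applies to every $\mu^{(t)}$. We start the dynamics from the all-zero state, which by (6) has probability at least $e^{-\beta M}(L+1)^{-n}$. So each sample takes polynomially many steps. ∎

**Proof of Theorem 5.2:**
Conjugating by diagonal single-qubit unitaries turns the off-diagonal part of $H_i$ into $-\Gamma_iX_i$ with $\Gamma_i\ge0$. This changes neither the spectrum nor $|\psi|^2$. The diagonal parts are affine functions of $x$, so they can be absorbed into $V$. Thus $H$ has the form (2).

Raise each $\Gamma_i$ to at least a small $\gamma>0$, which changes $H$ by at most $n\gamma$ in norm. For (a), take $n\gamma=\varepsilon/3$. For (b), take $n\gamma=\varepsilon^2\Delta/100$. The new gap is then at least $\Delta/2$. The new ground state has energy at most $E_0+2n\gamma$ for the old Hamiltonian, so its squared overlap with the old ground state is at least $1-2n\gamma/\Delta$. Hence the target distribution moves by less than $\varepsilon/3$. Below, $H$, $E_0$, $\psi$ and $M$ refer to the new Hamiltonian.

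Since $V\le W$, the matrix $e^{-H/M}$ is entrywise at least $e^{-W/M}\exp(\sum_i\Gamma_iX_i/M)$. So each of its entries is at least
$$c=e^{-1}(\gamma/M)^n.$$

(a) For $\beta\ge2/M$, write $e^{-\beta H}=e^{-H/M}e^{-(\beta-2/M)H}e^{-H/M}$. The middle factor has nonnegative entries, whose sum is at least its norm. Using $|E_0|\le M$,
$$c^2e^{-2}e^{-\beta E_0}\le a(\beta)\le e^{-\beta E_0}.$$
Take $\beta=2/M+2(3+2\ln(1/c))/\varepsilon$, and compute $\widehat a$ within a factor $e$ of $a(\beta)$ by Theorem 5.1. Then $-\beta^{-1}\ln\widehat a$ is within $\varepsilon/2$ of $E_0$.

(b) By Perron–Frobenius we may take $\psi>0$. From $\psi=e^{E_0/M}e^{-H/M}\psi$ and $\sum_x\psi(x)\ge1$, we get $\psi(x)\ge c/e$ for all $x$. Let
$$u=\frac{e^{-\beta(H-E_0)/2}|0^n\rangle}{\psi(0^n)},\qquad v=\frac{e^{-\beta(H-E_0)/2}|1^n\rangle}{\psi(1^n)}.$$
Both vectors are within Euclidean distance $\eta=(e/c)e^{-\beta\Delta/4}$ of $\psi$. By Cauchy–Schwarz,
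$$\sum_x|u(x)v(x)-\psi(x)^2|\le2\eta+\eta^2.$$
The distribution (7) is proportional to $uv$. It is therefore within $\varepsilon/3$ of $\psi^2$ for some $\beta=O(\Delta^{-1}\ln(1/(c\varepsilon)))$. Run the dynamics for (5) and output the middle layer. Theorem 4.4 and Lemma 5.3 bound the remaining error. ∎

## 6 Leftover proofs

**Proof of Lemma 2.1:**
We may assume $\lambda_2>0$. Increasing functions span all functions on $\Omega$, because adding a large multiple of $|x|$ makes any function increasing. So some increasing $f$ of mean zero has a nonzero projection $u$ on the $\lambda_2$-eigenspace. All eigenvalues are nonnegative, so $u=\lim_t\lambda_2^{-t}P^tf$. Hence $u$ is increasing and nonconstant.

Let $v=u-m$, where $m$ is a median of $u$. Each set $A=\{v|v|>t\}$ is increasing, so $Q(A,A^c)\ge\frac\phi2\min\{\mu(A),\mu(A^c)\}$. Integrating over $t$ gives
$$\frac\phi2\,\mathrm E(v^2)\le\frac12\sum_{x,x'}Q(x,x')\,\big|v(x)|v(x)|-v(x')|v(x')|\big|.$$
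Each absolute difference on the right is at most $|v(x)-v(x')|(|v(x)|+|v(x')|)$. By Cauchy–Schwarz, the right side is at most
$$\sqrt{(1-\lambda_2)\operatorname{Var}(u)}\,\sqrt{2\,\mathrm E(v^2)}.$$
Since $\operatorname{Var}(u)\le\mathrm E(v^2)$, we obtain $1-\lambda_2\ge\phi^2/8$. ∎

**Proof of Lemma 5.3:**
Let $\xi$ be the walk that starts at $0^n$ and flips bit $i$ at rate $\Gamma_i$, conditioned on $\xi(\beta)=1^n$. Put
$$F=\exp\Big(-\int_0^\beta V(\xi(t))\,dt\Big),\qquad F'=\exp\Big(-h\sum_{k=1}^LV(\xi(kh))\Big).$$
Both lie in $[e^{-\beta W},1]$. With $\kappa=\prod_i\sinh(\beta\Gamma_i)$, the Feynman–Kac formula gives $a(\beta)=\kappa\,\mathrm E(F)$ and $CZ=\kappa\,\mathrm E(F')$. The law of $\xi(\beta/2)$ reweighted by $F$ is (7). Reweighted by $F'$, it is the law of the middle layer. Both claims therefore follow from $\mathrm E|F-F'|\le3\varepsilon\,\mathrm E(F)$.

Let $J$ be the number of jumps of $\xi$. Each bit jumps a Poisson number of times, conditioned to be odd. Hence
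$$\mathrm E(2^J)=\prod_i2\cosh(\beta\Gamma_i)\le2^ne^{\beta\sum_i\Gamma_i}.$$
With $J_0=n+2\beta M+\log_2(1/\varepsilon)$, Markov's inequality gives
$$\Pr(J>J_0)\le\varepsilon e^{-\beta W}\le\varepsilon\,\mathrm E(F).$$
The Riemann sum errs only on the last time step and on steps that contain a jump. So $|\ln F-\ln F'|\le hW(J_0+1)\le\varepsilon$ when $J\le J_0$. Altogether,
$$\mathrm E|F-F'|\le(e^\varepsilon-1+\varepsilon)\,\mathrm E(F)\le3\varepsilon\,\mathrm E(F).$$
∎

## 7 Applications

### 7.1 A dichotomy for diagonal interactions

Fix a finite set $\mathcal F$ of rational-valued functions of Boolean variables. An instance of $\mathrm{Energy}(\mathcal F)$ is a sum of arbitrary single-qubit terms and nonnegative multiples of diagonal terms from $\mathcal F$, with polynomially bounded coefficients. The task is to decide whether $E_0\le\alpha$ or $E_0\ge\alpha+1/\mathrm{poly}(n)$.

**Corollary 7.1.** *If every function in $\mathcal F$ is submodular, then $\mathrm{Energy}(\mathcal F)$ is in promise-BPP. Otherwise it is StoqMA-complete.*

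**Proof:**
The first claim is Theorem 5.2(a). After the diagonal conjugation in its proof, every instance is a local Hamiltonian whose terms have nonpositive off-diagonal entries. So the problem is in StoqMA [3].

Suppose $f\in\mathcal F$ is not submodular. Then some fixing of all but two arguments turns $f$ into $\kappa x_ix_j$ plus an affine function, with $\kappa>0$. Enforce the fixing with fresh qubits that have large diagonal fields and no transverse field. Adjusting the single-qubit terms now gives any positive multiple of the Pauli term $Z_iZ_j$. The problem therefore contains the antiferromagnetic transverse-field Ising model, which is StoqMA-complete [23]. ∎

### 7.2 Particle systems

Two more models fit a common pattern. Each of $L$ layers has $n$ *slots*, of types $1,\dots,n$, and each slot is empty or holds a particle. Every type is *positive* or *negative*. A particle is encoded by $1$ in a positive slot and by $0$ in a negative slot. Write $\emptyset$ for an empty layer.

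**Lemma 7.2.** *For $L\ge0$, let $w_L$ be monotone systems of this kind, evaluable in polynomial time, in which the empty configuration has weight $1$. Let $\lambda_j>0$ satisfy $\sum_j\lambda_j\le1/2$, and assume the following.*

- ***(P1)** Adding a particle of type $j$ multiplies the weight by at most $\lambda_j$. The factor is exactly $\lambda_j$ for a negative particle added to a first layer without positive particles, and for a positive particle added to a last layer without negative particles.*
- ***(P2)** We have $w_L(\emptyset,y)=w_L(y,\emptyset)=w_{L-1}(y)$. If this weight is positive, the particles of $(\emptyset,y)$ can be moved back by one layer, one at a time in a fixed order of the slots, without changing the weight.*

*Then the partition function $Z_L$ has an FPRAS with running time polynomial in $n$, $L$ and $1/\varepsilon$.*

**Proof:**
By (P1), a slot of type $j$ is occupied with probability at most $\lambda_j$. Hence
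$$Z_{L-1}/Z_L=\Pr(\text{the first layer is empty})\ge1/2. \tag{8}$$
Let $D$ be the set of layers without positive particles, and $U$ the set of layers without negative particles. Then (S1) holds with $y\sim w_{L-1}/Z_{L-1}$. The allowed slots of $a$ and $b$ are occupied independently, with odds $\lambda_j$.

The path has three parts. It removes the particles of $a$, slot by slot. It then moves the particles of $y$ as in (P2), each by a removal followed by an insertion. Finally it inserts the particles of $b$, slot by slot. This is a fixed schedule of at most $2nL$ steps, some of them idle.

At any given step, the path enters a state $x$ with probability at most $w_L(x)/Z_{L-1}$. In the first and last parts, this follows from the equality case of (P1). In the middle part, the step and $x$ determine $y$, and $w_L(x)\ge w_{L-1}(y)$ because removals do not decrease the weight. The same bound holds for the initial state. By (8), the system slides with congestion $2(2nL+1)$.

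The empty configuration has probability at least $2^{-L}$, so Theorem 4.2 gives a polynomial-time sampler for every number of layers. Estimate the probability (8) for $1,\dots,L$ layers and apply Theorem 2.3. ∎

**Quantum Potts model.** Let $G=(S,E)$ be a graph with $q\ge2$ colors at each vertex. Let $\Delta_e$ be the projection onto colorings in which the edge $e$ is monochromatic. Let $\Pi_v$ be the projection of the color of $v$ onto the uniform superposition. The ferromagnetic quantum Potts Hamiltonian is
$$H=-\sum_{e\in E}J_e\Delta_e-\sum_{v\in S}\Gamma_v\Pi_v,\qquad J_e,\Gamma_v\ge0.$$
Here we put $M=\sum_eJ_e+\sum_v\Gamma_v$.

**Corollary 7.3.** *For every graph and every $q$, one can compute $E_0$ to additive error $\varepsilon$, with probability at least $3/4$, in time polynomial in $|S|$, $\log q$ and $M/\varepsilon$.*

**Proof:**
Write $H=-\sum_{j=1}^nc_jO_j$, where the $O_j$ are the projections above and $c_j>0$. Let $h=\beta/L$ with $L\ge2\beta M+6\beta^2M^2$. Define
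$$T=(I+hc_nO_n)\cdots(I+hc_1O_1),\qquad Z_L=\langle\sigma_0|T^L|\mathbf u\rangle,$$
where $\sigma_0$ is a constant coloring and $\mathbf u$ is the sum of all basis vectors. Expand the product, and call a slot occupied if its factor $hc_jO_j$ is chosen. This defines $w_L$.

Draw a time line for each vertex. An occupied $\Delta_e$-slot joins two lines, and an occupied $\Pi_v$-slot cuts a line. The matrix entry of the chosen product of projections is $q^{k-m}$. Here $m$ is the number of cuts, and $k$ is the number of components that do not reach the final time. Declare the $\Delta$-slots positive and the $\Pi$-slots negative. Then $w_L$ is a random-cluster weight with the final time wired, so it is a monotone system [13].

Adding a particle never increases $k-m$. Also $\Pi_v|\mathbf u\rangle=|\mathbf u\rangle$ and $\langle\sigma_0|\Delta_e=\langle\sigma_0|$. This proves (P1) with $\lambda_j=hc_j$. Moving the particles in time order leaves the product of projections unchanged, which proves (P2). So $Z_L$ has an FPRAS.

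It remains to relate $Z_L$ to $E_0$. Both $T$ and $e^{-hH}$ are within $h^2M^2$ of $I-hH$ in norm, and $\|e^{-hH}\|=e^{-hE_0}\ge1$. Hence
$$\|T^L-e^{-\beta H}\|\le e^{-\beta E_0}\big((1+2h^2M^2)^L-1\big)\le\tfrac12e^{-\beta E_0}.$$
Replacing $\sigma_0$ by another coloring either preserves each term of the expansion or makes it zero. Since $T$ has nonnegative entries,
$$q^{-|S|}\|T^L\|\le q^{-|S|}\langle\mathbf u|T^L|\mathbf u\rangle\le Z_L\le q^{|S|/2}\|T^L\|.$$
Thus $|\ln Z_L+\beta E_0|\le|S|\ln q+1$. Take $\beta=(|S|\ln q+2)/\varepsilon$ and estimate $Z_L$ within a factor $e$. ∎

**Widom–Rowlinson gas.** This classical model [27] is the continuum version of bipartite independent sets. It has particles of two species in $\mathbb R^d$, with activities $z_A,z_B>0$, and particles of different species must be more than distance $1$ apart. Let $\Xi(\ell)$ be its partition function in $[0,\ell]^d$. The *pressure* is $p=\lim_\ell\ell^{-d}\ln\Xi(\ell)$. For $d\ge2$, two phases coexist at large equal activities [24].

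**Corollary 7.4.** *Fix $d$, and let $z\ge\max\{1,z_A,z_B\}$ be an integer. One can compute $p$ to additive error $\varepsilon$, with probability at least $3/4$, in time polynomial in $z/\varepsilon$.*

**Proof:**
Let $\ell$ be a large integer, $r=8z\ell^d$ and $L=\ell r$. Divide space into cells of side $1/r$, indexed by $\mathbb Z^d$. Give a cell weight $e^{z_A/r^d}-1$ if it holds species $A$, and similarly for $B$. Forbid unlike pairs whose indices are within distance $r$.

Layer $k$ consists of the $B$-cells with first index $k$ and the $A$-cells with first index $r+k$. The other indices range over $1,\dots,\ell r$. Call $A$ positive and $B$ negative. Every constraint then has the form $x_i\le x_j$, so the system is monotone. The weights in one layer sum to at most $4z\ell^{d-1}/r\le1/2$.

If the first layer contains no $A$, its $B$-cells are out of range of every $A$. The corresponding statement holds for the last layer, which gives (P1). For (P2), move the particles in increasing order of their first index. A moved particle is then farther from every unmoved particle than it was before. So $Z_L$ has an FPRAS.

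We compare $Z_L$ with $\Xi(\ell)$. Deleting particles preserves admissibility, so changing the activity measures by total mass $m$ changes the log-partition function by at most $m$. The value $Z_L$ lies between the continuum partition functions with exclusion distances $1\pm\sqrt d/r$. Rescaling these distances to $1$ changes the activity measures by $O(z\ell^d/r)$. Aligning the boxes of the two species changes them by $O(z\ell^{d-1})$. Hence
$$|\ln Z_L-\ln\Xi(\ell)|=O(z\ell^{d-1}).$$
Tiling a large cube by cubes of side $\ell$, first without gaps and then with unit gaps, gives $p\ell^d\le\ln\Xi(\ell)\le p(\ell+1)^d$. Since $p\le2z$, we conclude that $\ell^{-d}\ln Z_L=p+O(z/\ell)$. Take $\ell=O(z/\varepsilon)$. ∎

## 8 Discussion

The main open question is whether every efficiently evaluable monotone system has an FPRAS. Independent copies of any positive system satisfy (S1), so Lemma 4.3 applies to them. What fails is (S2): translating by a whole copy requires one copy to change phase. A thin layer changes phase at almost no cost, and this is exactly what the continuous direction supplies.

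For the same reason we do not cover the classical Potts model on $\mathbb Z^3$ at all temperatures. It would be interesting to know whether translation invariance in several lattice directions can replace invariance in one continuous direction.

We have not optimized the exponents. A single interface diffusing across $L$ layers already needs order $L^3$ steps, while the bound in Theorem 4.4 grows like $L^8$.

## References

[1] H. Berestycki and L. Nirenberg, On the method of moving planes and the sliding method. *Bol. Soc. Brasil. Mat.* 22, 1991.

[2] S. Bravyi, Monte Carlo simulation of stoquastic Hamiltonians. *Quantum Inf. Comput.* 15, 2015.

[3] S. Bravyi, A. Bessen and B. Terhal, Merlin-Arthur games and stoquastic complexity. arXiv:quant-ph/0611021, 2006.

[4] S. Bravyi and D. Gosset, Polynomial-time classical simulation of quantum ferromagnets. *Phys. Rev. Lett.* 119, 2017.

[5] S. Bravyi and M. Hastings, On complexity of the quantum Ising model. *Comm. Math. Phys.* 349, 2017.

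[6] E. Crosson and A. Harrow, Rapid mixing of path integral Monte Carlo for 1D stoquastic Hamiltonians. *Quantum* 5, 2021.

[7] E. Crosson and S. Slezak, Classical simulation of high temperature quantum Ising models. arXiv:2002.02232, 2020.

[8] M. Dyer and A. Frieze, Computing the volume of convex bodies: a case where randomness provably helps. *Proc. Sympos. Appl. Math.* 44, 1991.

[9] M. Dyer, L. A. Goldberg, C. Greenhill and M. Jerrum, The relative complexity of approximate counting problems. *Algorithmica* 38, 2004.

[10] C. Fortuin, P. Kasteleyn and J. Ginibre, Correlation inequalities on some partially ordered sets. *Comm. Math. Phys.* 22, 1971.

[11] L. A. Goldberg and M. Jerrum, The complexity of ferromagnetic Ising with local fields. *Combin. Probab. Comput.* 16, 2007.

[12] L. A. Goldberg and M. Jerrum, Approximating the partition function of the ferromagnetic Potts model. *J. ACM* 59, 2012.

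[13] G. Grimmett, *The Random-Cluster Model*. Springer, 2006.

[14] H. Guo, H. Liu, X. Yang, Y. Yin and Y. Zhang, Optimal simulated annealing for partition function estimation. arXiv:2609.20337, 2026.

[15] M. Hastings, Obstructions to classically simulating the quantum adiabatic algorithm. *Quantum Inf. Comput.* 13, 2013.

[16] M. Jerrum and A. Sinclair, Polynomial-time approximation algorithms for the Ising model. *SIAM J. Comput.* 22, 1993.

[17] M. Jerrum and A. Sinclair, Approximating the permanent. *SIAM J. Comput.* 18, 1989. (The canonical path method.)

[18] V. Kolmogorov, A faster approximation algorithm for the Gibbs partition function. *COLT*, 2018.

[19] S. Kudekar, T. Richardson and R. Urbanke, Threshold saturation via spatial coupling: why convolutional LDPC ensembles perform so well over the BEC. *IEEE Trans. Inform. Theory* 57, 2011.

[20] J. Liu and Y. Yin, Approximating #BIS in $\exp(\widetilde O(n^{1/3}))$ time. arXiv:2611.06657, 2026.

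[21] L. Lovász, Submodular functions and convexity. In *Mathematical Programming: The State of the Art*, Springer, 1983.

[22] Ş. Nacu, Glauber dynamics on the cycle is monotone. *Probab. Theory Related Fields* 127, 2003.

[23] S. Piddock and A. Montanaro, The complexity of antiferromagnetic interactions and 2D lattices. *Quantum Inf. Comput.* 17, 2017.

[24] D. Ruelle, Existence of a phase transition in a continuous classical system. *Phys. Rev. Lett.* 27, 1971.

[25] A. Sinclair and M. Jerrum, Approximate counting, uniform generation and rapidly mixing Markov chains. *Inform. and Comput.* 82, 1989.

[26] D. Štefankovič, S. Vempala and E. Vigoda, Adaptive simulated annealing: a near-optimal connection between sampling and counting. *J. ACM* 56, 2009.

[27] B. Widom and J. Rowlinson, New model for the study of liquid–vapor phase transitions. *J. Chem. Phys.* 52, 1970.

[28] A. Yedla, Y.-Y. Jian, P. Nguyen and H. Pfister, A simple proof of Maxwell saturation for coupled scalar recursions. *IEEE Trans. Inform. Theory* 60, 2014.
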